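# Unbounded Arnold diffusion for all values of the parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Arnold's 1964 Hamiltonian has trajectories whose actions tend to infinity, at the rate $\log t$, whenever its two parameters are nonzero. No smallness or genericity condition is imposed. The same holds, for all nonzero amplitudes, in complete families of trigonometric potentials on flat two-dimensional tori, including a particle in three plane waves. The proof computes the exponentially small splitting of approximate whiskers for every large frequency, resonant or not, and then uses variational shadowing.

MSC2010 numbers: 37J40

*Keywords*: Arnold diffusion, unbounded orbits, exponentially small splitting, Hamilton–Jacobi equation

## 1. Introduction

### 1.1. Main results

We study Hamiltonians with $2+1/2$ degrees of freedom
$$H(x,y,t)=\frac{|y|^2}{2}+V(x,t),\qquad V(x,t)=\sum_{k\in\mathcal K}V_k(t)e^{ik\cdot x},\qquad x,y\in\mathbb R^2. \tag{1}$$
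Here $\mathcal K=-\mathcal K$ is a finite subset of a lattice, and the $V_k=\overline{V_{-k}}$ are trigonometric polynomials. The term $k=0$ does not affect the motion and is omitted.

We call $H$ *globally unstable along a unit vector* $\mathbf e$ if there are $C,v_0\ge1$ with the following property. For every $C^1$ function $v:\mathbb R\to[v_0,\infty)$ with $|\dot v|\le e^{-Cv}$, some trajectory satisfies
$$|y(t)-v(t)\mathbf e|\le C\qquad\text{for all }t\in\mathbb R .$$
The choice $v=C^{-1}\log\sqrt{K^2+t^2}$, with $K$ large, gives a trajectory with $|y(t)|=C^{-1}\log t+O(1)$ as $t\to\infty$. Other choices give trajectories that are bounded in the past and escape in the future, or that have $\liminf|y|<\limsup|y|=\infty$.

Our first result concerns the example of Arnold [1].

**Theorem 1.** *For all real $\varepsilon\ne0$ and $\mu\neq0$, the Hamiltonian*
$$H=\frac{y_1^2+y_2^2}{2}+\varepsilon(\cos x_1-1)\bigl(1+\mu(\sin x_2+\cos t)\bigr) \tag{2}$$
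*is globally unstable along $(1,-1)/\sqrt2$.*

The mechanism depends on the position of the harmonics, and not on their size. We use two hypotheses.

- **(H1)** There are linearly independent $\alpha,\beta\in\mathcal K$ with $\mathcal K\subset\mathbb Z\alpha+\mathbb Z\beta$, and $V_\alpha$ is a nonzero constant.
- **(H2)** $0<\alpha\cdot\beta<|\alpha|^2$, and $|\alpha\cdot k|\le\alpha\cdot\beta$ for all $k\in\mathcal K\setminus\{\pm\alpha\}$.

**Theorem 2.** *Assume (H1), (H2), and $V_\beta=b_1e^{il_1t}+b_2e^{il_2t}$ with $b_1b_2(l_1-l_2)\neq0$. Then (1) is globally unstable along a direction orthogonal to $\alpha$, whatever the other coefficients $V_k$ are.*

Three harmonics are already enough.

**Theorem 3.** *Let $k_1+k_2+k_3=0$, where $k_1,k_2,k_3\in\mathbb R^2$ are the sides of a nondegenerate triangle with no right angle. Let*
$$V=\sum_{j=1}^3b_j\cos(k_j\cdot x-\nu_jt+\phi_j).$$
*If $b_1b_2b_3(\nu_1+\nu_2+\nu_3)\ne0$, then $|y|^2/2+V$ is globally unstable along some direction. Otherwise $y$ is bounded on every trajectory.*

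Delshams and Schaefer [11, 12] studied the Hamiltonian
$$\frac{p^2}{2}+\cos q-1+\frac{I^2}{2}+\varepsilon\cos q\;g(\varphi,t), \tag{3}$$
where $g$ has two independent harmonics. They proved drift across $[-I^*,I^*]$ for $\varepsilon$ below a threshold that depends on $I^*$. For their two model perturbations we obtain infinite drift at fixed $\varepsilon$.

**Theorem 4.** *Let $b_1b_2\ne0$ and $y=(p,I)$.*

1. *If $g=b_1\cos\varphi+b_2\cos t$, then (3) is globally unstable along $(1,-1)/\sqrt2$ for every $\varepsilon\neq0$.*
2. *If $g=b_1\cos\varphi+b_2\cos(\varphi-t)$, there is $\varepsilon^*(b_1,b_2)>0$ such that (3) is globally unstable along $(0,1)$ for $0<|\varepsilon|<\varepsilon^*$.*

All four results follow from Theorem 5 below. Section 2 constructs approximate whiskered tori, Section 3 computes their splitting, and Section 4 constructs the trajectories. One fixed point argument is left to Appendix A.

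### 1.2. Necessity and scope of the assumptions

If $\varepsilon\mu=0$, Hamiltonian (2) is autonomous and $y$ is bounded. Theorem 1 therefore determines exactly when Arnold's example has unbounded trajectories. If the product in Theorem 3 vanishes, the potential is autonomous in a uniformly moving frame, which proves the last assertion of that theorem. If (H2) held with $\alpha\cdot\beta=0$, the two degrees of freedom would decouple.

The threshold $v_0$ depends on the parameters. In (2), our trajectories follow the resonance $y_1+y_2=0$, whereas Arnold's follow $y_1=0$. We make no claim about drift across a fixed bounded region as $\varepsilon\to0$. We also use convexity in $y$, so the negative sign of the pendulum allowed in [12] is not covered.

### 1.3. Reduction to a pendulum and a rotor

Assume (H1) and (H2). After a translation in $x$ we have $V_\alpha>0$. Put
$$a=\frac{\alpha\cdot\beta}{|\alpha|^2},\qquad q=-\alpha\cdot x,\qquad \varphi=(\beta-a\alpha)\cdot x,\qquad m=\frac{|\beta-a\alpha|^2}{|\alpha|^2},\qquad \nu=\frac1{|\alpha|\sqrt{2V_\alpha}} .$$
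For $k=n'\alpha+n\beta$ we have $k\cdot x=n\varphi-(n'+na)q$, where $n'+na=\alpha\cdot k/|\alpha|^2$. By (H2), $n\ne0$ unless $k=\pm\alpha$.

Call the old time $s$, and take $s/\nu$ as the new time $t$. The equations of motion become those of
$$H=\frac{p^2}{2}+\cos q-1+\frac{mI^2}{2}+\kappa\,h(q,\varphi,s),\qquad s=\nu t, \tag{4}$$
with $\kappa=1$ and $h=V/(2V_\alpha)-\cos q$. The perturbation is a real finite sum
$$h=\sum_jh_j,\quad h_j=c_je^{i(n_j\varphi-a_jq+l_js)},\qquad n_j\in\mathbb Z\setminus\{0\},\quad l_j\in\mathbb Z,\quad a_j\in n_ja+\mathbb Z,\quad |a_j|\le a. \tag{5}$$

From now on we consider any system (4)–(5) with $m,\nu>0$ and $0<a\le1$, for $(q,\varphi)\in\mathbb R^2$. It is $2\pi$-periodic in $\varphi$ and $s$, and it is invariant under
$$\mathcal T(q,\varphi)=(q+2\pi,\varphi+2\pi a).$$
The separatrix of the pendulum is $q_0(u)=4\arctan e^u$. On it, $p=p_0(q):=2\sin(q/2)$.

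Two explicit objects govern the splitting. The first is the trigonometric polynomial
$$B(s)=\sum_{n_j=1,\ a_j=a}c_je^{il_j(s+i\pi\nu/2)}.$$
For (1), it is a nonzero multiple of $V_\beta(s+i\pi\nu/2)$.

The second is an averaged potential. For large $\omega$, let $\Lambda_j(q)=n_j\omega+l_j\nu-a_jp_0(q)$. Summing over ordered pairs, put
$$\mathcal P(q,s)=\frac12\sum_{n_j+n_{j'}=0}(a_ja_{j'}+mn_jn_{j'})\frac{h_jh_{j'}}{\Lambda_j\Lambda_{j'}}=\sum_l\mathcal P_l(q)e^{ils}. \tag{6}$$
In this sum $a_j+a_{j'}\in\mathbb Z$, so $\mathcal P_l(0)=\mathcal P_l(2\pi)$. We can therefore define
$$\mathcal M_l(\omega)=\int_{\mathbb R}\bigl(\mathcal P_l(q_0(u))-\mathcal P_l(0)\bigr)e^{il\nu u}\,du .$$

**Theorem 5.** *Assume that $B\not\equiv0$ has no multiple real zero, and that at least one of the following holds:*

- *(a) the function $|B|$ on $\mathbb R$ does not extend to an entire function;*
- *(b) $\liminf_{\omega\to\infty}\omega^3|\mathcal M_l(\omega)|>0$ for some $l\ne0$.*

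*Let $\kappa\ne0$ be arbitrary if $a<1$, and small enough if $a=1$. Then there are $\omega_0,C>0$ such that, for every $C^1$ function $v:\mathbb R\to[\omega_0,\infty)$ with $|\dot v|\le e^{-10v}$, some trajectory of (4) satisfies*
$$|p(t)|\le3,\qquad |mI(t)-v(t)|\le C/v(t)\qquad\text{for all }t\in\mathbb R. \tag{7}$$

Undoing the linear changes above, this conclusion gives global instability of (1) along $(\beta-a\alpha)/|\beta-a\alpha|$.

*Remark.* By Neishtadt's averaging theorem [22], a trajectory of (4) with bounded $p$ has $|I(t)|=O(\log t)$. Thus the order of growth is optimal along the resonance. We do not use this fact.

### 1.4. Types of splitting

The perturbation parameter is $1/\omega$, where $\omega$ is the frequency of the rotor. When $a<1$, the function $h$ is less singular than $\cos q$ at the complex singularities of the separatrix. For this reason its size is irrelevant.

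The tori of frequency $(\omega,\nu)$ need not persist. However, $h$ is entire in $s$, and this yields approximate whiskers for every large $\omega$, with an error far smaller than their splitting. Gaps and Diophantine conditions then play no role.

After normalization, the splitting potential has the form
$$F_0(s)+\delta\operatorname{Re}\bigl(A(s)e^{i\theta}\bigr)+O(\delta^2),\qquad\delta\asymp e^{-\pi\omega/2},$$
with $A$ close to a multiple of $B$. The main point is to show that the approximate minimum over $\theta$, which is $F_0-\delta|A|$, is not constant. In case (b) the first term dominates. In case (a) we need no lower bound on $F_0$: it is holomorphic in a wide strip, so it cannot cancel $\delta|A|$.

### 1.5. About the models and related work

Arnold's proof [1] and the variational proof of Bessi [6] give finite drift in (2) when $\mu$ is exponentially small with respect to $\varepsilon$. The existence of unstable orbits without this condition is recorded as an open question in [3, §2.3.2].

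Diffusion is known for typical smooth perturbations of convex integrable systems [4, 19], and for generic analytic a priori unstable or chaotic systems [8, 14, 16]. The recent preprint [18] treats residual sets of analytic a priori stable systems. It concerns autonomous systems on bounded action domains and gives no time estimate. These genericity theorems do not decide whether a given trigonometric polynomial diffuses.

Unbounded trajectories occur in Mather's acceleration problem [7, 10]. That mechanism needs a hyperbolic closed geodesic, and a flat torus has none.

Closer in method are the works on three time scales [5, 15], where the coupling is small, and the use of a large action in the restricted three-body problem with small eccentricity [17]. Lower bounds for the splitting along a continuous family of tori are proved in [9] for specially constructed perturbations.

We borrow several ideas, although all the estimates we need are proved here.

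- The Hamilton–Jacobi description of the splitting is due to Lochak, Marco and Sauzin [21, 23].
- Continuation to the singularities of the separatrix, followed by a flow-box argument, goes back to Lazutkin. We follow the scheme of [2, 13].
- Minimizing the action over curves that pass through prescribed windows is Bessi's method [6].
- A vertex $\alpha$ of the spectrum and a neighbor $\beta$ play a similar role in the nonintegrability theorem of Kozlov and Treshchev [20].

## 2. Inner dynamics

Replacing $h$ by a real multiple, we may assume $0<\kappa\le1$. Put
$$\ell=2a,\qquad \eta=\kappa\,\omega^{\max(\ell,7/4)-2}.$$
We always assume that $\eta$ is small and $\omega\ge\omega_0(\kappa)$. If $a<1$, then $\eta\to0$ as $\omega\to\infty$. If $a=1$, then $\eta=\kappa$. Positive constants $c,C$ do not depend on $\omega$ or $\kappa$.

A quantity is *negligible* if it is bounded by $C\omega^Ce^{-12\omega}$. We write $f\approx g$ when $f-g$ is negligible. The average in $\varphi$ is denoted by $\langle f\rangle$.

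Fix $R_0\ge1$ such that all zeros of $B$ lie in $|\operatorname{Im}s|<R_0$. Let $R_1=4R_0+2\nu+2$ and $R=R_1+48\nu$.

### 2.1. Approximate whiskers

For a function
$$S=\frac\omega m\varphi-\Bigl(\frac{\omega^2}{2m}+E\Bigr)t-4\cos\frac q2+\sigma(q,\varphi,\nu t), \tag{8}$$
the Hamilton–Jacobi expression $S_t+H$, evaluated at $(p,I)=(S_q,S_\varphi)$, equals $\mathcal L\sigma+Q(\sigma)+\kappa h-E$. Here
$$\mathcal L=p_0\partial_q+\omega\partial_\varphi+\nu\partial_s,\qquad Q(\sigma)=\tfrac12\sigma_q^2+\tfrac m2\sigma_\varphi^2 .$$
In the variable $\xi=\tan(q/4)=e^u$ we have
$$p_0\partial_q=\xi\partial_\xi=\partial_u,\qquad \partial_q=\frac{1+\xi^2}{4}\partial_\xi,\qquad e^{-ia_jq}=\Bigl(\frac{1-i\xi}{1+i\xi}\Bigr)^{2a_j}. \tag{9}$$

Let $d=\pi/2-1/\omega$. Taking $|\arg\xi|\le\pi$, define
$$\mathcal D=\{0\}\cup\{\xi\neq0:\ \log|\xi|+|\arg\xi|<d\},\qquad \tau=|1+\xi^2| .$$
The domain $\mathcal D$ is star-shaped and contains the disc $|\xi|\le1/5$. On it, $c/\omega\le\tau\le C$. For $f=\sum f_{nl}(\xi)e^{i(n\varphi+ls)}$ with holomorphic coefficients, set
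$$\|f\|_r=\sum_{n,l}e^{|n|+R|l|}\sup_{\mathcal D}\tau^r|f_{nl}| .$$

Fix an even Lipschitz function $\chi:\mathbb R\to[0,1]$, equal to $1$ on $[-\frac14,\frac14]$ and to $0$ outside $(-\frac12,\frac12)$. Let $\Pi$ multiply $f_{nl}$ by $\chi_l=\chi(l\nu/\omega)$. If $\|f\|_r$ grows at most polynomially in $\omega$, then $(1-\Pi)f$ is negligible on $|\operatorname{Im}\varphi|\le1$, $|\operatorname{Im}s|\le R_1$.

Write $\Omega=n\omega+l\nu$. The modes retained by $\Pi$ have no small divisors:
$$|\Omega|\ge\max(|n|\omega/2,\ |l|\nu)\qquad\text{if }|l|\nu\le\omega/2. \tag{10}$$
For these modes with $(n,l)\ne(0,0)$, define
$$(\mathcal Gf)_{nl}(\xi)=\chi_l\int f_{nl}(\xi e^{-w})e^{-i\Omega w}\,dw, \tag{11}$$
where $w$ runs from $0$ to infinity along the ray $(1-\frac i2\operatorname{sgn}\Omega)\mathbb R_+$. Put $(\mathcal Gf)_{00}=\int_0^\xi(f_{00}(w)-f_{00}(0))\,dw/w$, and set the remaining modes equal to zero. Integration by parts gives
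$$\mathcal L\mathcal Gf=\Pi f-f_{00}(0).$$
Below, $\nabla=(\partial_q,\partial_\varphi)$.

**Proposition 6.** *There are a real constant $E$ and a function $\sigma=\sigma_1-\rho$, real for real arguments, with $\sigma_1=-\kappa\mathcal Gh$ and $\rho=\mathcal GQ(\sigma)$, such that*
$$\mathcal L\sigma+Q(\sigma)+\kappa h-E=(1-\Pi)Q(\sigma), \tag{12}$$
$$\begin{gathered}\|\sigma_1\|_\ell+\|\nabla\sigma_1\|_\ell\le C\kappa/\omega,\qquad \|\rho\|_\ell+\|\nabla\rho\|_\ell\le C\eta\kappa/\omega,\\ \|Q(\sigma)\|_{2\ell}+\|\nabla\rho\|_{2\ell-1}\le C\kappa^2/\omega^2.\end{gathered} \tag{13}$$
*Moreover, $E$ and the values of $\sigma$ for $0\le q\le\pi$ and real $\varphi,s$ are $C$-Lipschitz functions of $\omega$.*

The proof is in Appendix A.

Call this solution $(\sigma^u,E^u)$. The function $h(2\pi-q,-\varphi,-s)$ also has the form (5). Let $(\check\sigma,E^s)$ be the corresponding solution, and put
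$$\sigma^s(q,\varphi,s)=-\check\sigma(2\pi-q,-\varphi,-s).$$
Then $(\sigma^s,E^s)$ satisfies (12) for $e^{-u}\in\mathcal D$, and it satisfies (13) in the variable $e^{-u}$. Through (8), the two solutions describe the whisker leaving $q=0$ and the whisker arriving at $q=2\pi$.

### 2.2. The approximate torus

We now join the two whiskers at $q=0$.

**Proposition 7.** *On the slab $|q|\le\pi+\frac12$ there is a $C^1$ function $U=U_\omega(q,\varphi,t)$ with the following properties.*

1. *$U_t+H\approx0$ at $(p,I)=(U_q,U_\varphi)$. The functions $U_q,U_\varphi$ are $C$-Lipschitz, and*
$$U_q=2|\sin(q/2)|+O(1/\omega),\qquad mU_\varphi=\omega+O(1/\omega).$$
2. *Let $\Xi=\partial_t+U_q\partial_q+mU_\varphi\partial_\varphi$. There are periodic functions $\gamma,\psi$, of size $O(1/\omega)$ in $C^1$, and a number $\tilde\omega=\omega+O(1/\omega)$, such that the coordinates*
$$\zeta=q-\gamma(\varphi,\nu t),\qquad \vartheta=\varphi+\psi(\varphi,\nu t)-\tilde\omega t$$
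*satisfy $c|\zeta|\le\Xi\zeta\le C|\zeta|$ and $|\Xi\vartheta|\le C|\zeta|$, up to negligible errors.*
3. *$U(\pi,\varphi,t)-U(-\pi,\varphi-2\pi a,t)\approx(\sigma^u-\sigma^s)(\pi,\varphi,\nu t)+\mathrm{const}$.*
4. *If $|\omega-\omega'|\le1$, the oscillation of $U_\omega-U_{\omega'}$ on a subset of $\{q=-\pi\}$ of diameter $O(1)$ is $O(\omega|\omega-\omega'|)$, up to a negligible error.*

*Proof.* Put $\hat\sigma=\sigma^s\circ\mathcal T$ and
$$\Gamma=-8\cos(q/2)+\sigma^u-\hat\sigma .$$
This function is holomorphic for $|q|<\frac12$, $|\operatorname{Im}\varphi|<1$, $|\operatorname{Im}s|<R$. Since $\Gamma_q=4\sin(q/2)+O(1/\omega)$, it has a unique critical point in $q$. This point $q=\gamma(\varphi,s)=O(1/\omega)$ is holomorphic in $(\varphi,s)$. Let $\Gamma_0(\varphi,s)$ be the critical value.

Subtracting the two Hamilton–Jacobi equations gives, for $|\operatorname{Im}s|\le R_1$,
$$Z_1\Gamma\approx E^u-E^s,\qquad Z_1=\nu\partial_s+\tfrac12(\sigma^u_q+\hat\sigma_q)\partial_q+\bigl(\omega+\tfrac m2(\sigma^u_\varphi+\hat\sigma_\varphi)\bigr)\partial_\varphi. \tag{14}$$
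On $q=\gamma$ this reads $Z_0\Gamma_0\approx E^u-E^s$, where $Z_0=\nu\partial_s+(\omega+b)\partial_\varphi$ and $b(\varphi,s)=O(1/\omega)$.

For functions of $(\varphi,s)$ use the norms $|f|_r=\sum|f_{nl}|e^{|n|/2+r|l|}$. The first derivatives of $\Gamma_0$ are bounded in $|\cdot|_{R-1}$. Their modes with $|l|\nu>\omega/4$ are therefore negligible in $|\cdot|_1$. Applying (10) to the other nonzero modes, we obtain, up to a negligible error,
$$\omega|\partial_\varphi\Gamma_0|_1+\nu|\partial_s\Gamma_0|_1\le3|b|_1|\partial_\varphi\Gamma_0|_1 .$$
The right side can be absorbed into the left. Hence $d\Gamma_0\approx0$, and then $E^u\approx E^s$.

Define
$$U=\frac\omega m\varphi-\Bigl(\frac{\omega^2}{2m}+E^u\Bigr)t+\begin{cases}-4\cos(q/2)+\sigma^u,&q\ge\gamma,\\ \ \ \,4\cos(q/2)+\hat\sigma+\Gamma_0,&q\le\gamma.\end{cases}$$
The two expressions differ by $\Gamma-\Gamma_0$, which vanishes with its first derivatives on $q=\gamma$. Properties 1, 3 and 4 now follow from Proposition 6 and Cauchy estimates.

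To prove 2, differentiate (14) in $q$. On $q=\gamma$ we have $\Gamma_q=0$ and $\Gamma_\varphi\approx0$, so $Z_1\Gamma_q\approx0$ there. Since $\Gamma_{qq}=2+O(1/\omega)$ on this surface, it follows that $Z_1\zeta\approx0$ on it. The fields $\Xi$ and $Z_1$ differ negligibly there, so $\Xi\zeta\approx0$ when $\zeta=0$. Also,
$$\partial_q(\Xi\zeta)=\operatorname{sgn}(\zeta)\cos(q/2)+O(1/\omega).$$
Integrating in $q$ gives the bounds on $\Xi\zeta$.

Finally, solve
$$(\omega\partial_\varphi+\nu\partial_s)\psi=-\Pi(b+b\psi_\varphi)+(b+b\psi_\varphi)_{00}.$$
By (10), this defines a contraction for $\psi_\varphi$ in $|\cdot|_{R-1}$, with constant $O(\omega^{-2})$. Put $\tilde\omega=\omega+(b+b\psi_\varphi)_{00}$. Then $Z_0(\varphi+\psi)\approx\tilde\omega$, so $\Xi\vartheta\approx0$ when $\zeta=0$. The derivative $\partial_q(\Xi\vartheta)$ is bounded, which completes the proof. ∎

## 3. Splitting potential

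### 3.1. Definition and flow-box coordinates

The *splitting potential* is $\Delta(u,\varphi,s)=\sigma^u-\sigma^s$, evaluated at $q=q_0(u)$. It is defined on the rhombus
$$\Diamond=\{u:\ |\operatorname{Re}u|+|\operatorname{Im}u|<d\}.$$
There the weights $\tau(e^{u})$ and $\tau(e^{-u})$ are comparable to $|\cosh u|$, which we denote by $\tau$ in this section.

We have $\partial_q=\frac12\cosh u\,\partial_u$ and $E^u\approx E^s$. Subtracting the two equations (12) therefore gives $Z\Delta\approx0$ for $|\operatorname{Im}s|\le R_1$, where
$$Z=\mathcal L+\mathfrak a\,\partial_u+\mathfrak b\,\partial_\varphi,\qquad \mathfrak a=\tfrac14\cosh u\,(\sigma^u_q+\sigma^s_q),\qquad \mathfrak b=\tfrac m2(\sigma^u_\varphi+\sigma^s_\varphi).$$

**Lemma 8.** *There are holomorphic functions $X,Y$ on $u\in\Diamond$, $|\operatorname{Im}\varphi|<1$, $|\operatorname{Im}s|<R$, periodic in $\varphi,s$ and real for real arguments, such that $|X|+|Y|\le C\eta$ and, for $|\operatorname{Im}s|\le R_1$,*
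$$Z(\varphi+X)\approx\omega(1+\mathfrak a),\qquad Z(s+Y)\approx\nu(1+\mathfrak a).$$

*Proof.* Let $z=(\omega\tau)^{-3/4}$. Then $z\le C$ and $(\omega\tau)^{-1}\le Cz$. Moreover, $\int z^2|du|\le C/\omega$ along any segment in $\Diamond$. Put
$$[f]_r=\sum e^{|n|+R|l|}\sup_\Diamond z^{-r}|f_{nl}|,\qquad [f]=[f]_1+[\langle f\rangle]_2 .$$
We have $\kappa\omega^{-1}\tau^{1-\ell}\le C\eta z$ and $\langle\sigma_1\rangle=0$. Hence (13) gives
$$[\mathfrak a]_1\le C\eta,\qquad[\langle\mathfrak a\rangle]_2\le C\eta^2,\qquad[\mathfrak b]_1\le C\omega\eta,\qquad\langle\mathfrak b\rangle=0. \tag{15}$$

Define $(\mathcal Hf)_{nl}=\chi_lg$, where
$$g(u)=\int_{id\operatorname{sgn}\Omega}^uf_{nl}(w)e^{i\Omega(w-u)}\,dw$$
along a segment, with $\operatorname{sgn}0=0$. Then $g'=f_{nl}-i\Omega g$, so $\mathcal L\mathcal H=\Pi$. On the segment, $|e^{i\Omega(w-u)}|\le e^{-|\Omega||w-u|/\sqrt2}$.

Suppose that $n\ne0$ and $|f_{nl}|\le z$. From (10) and the inequality $z(w)\le Cz(u)(1+\omega|w-u|)$ we get $|g|\le Cz/|\Omega|$.

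Suppose that $n=0$ and $|f_{0l}|\le z^2$. Then $|g|\le C/\omega$, and we claim that $|\Omega g|\le Cz$. The part of the segment where $\tau(w)\ge\tau(u)/2$ contributes at most $Cz(u)^2$. On the rest, $|w-u|\ge c\tau(u)$, so the contribution is at most
$$C|\Omega|e^{-c|\Omega|\tau(u)}/\omega\le C/(\omega\tau(u))\le Cz(u).$$

Together these bounds give
$$\omega[\mathcal Hf]_0+\omega[\partial_\varphi\mathcal Hf]_1+[\partial_u\mathcal Hf]_1\le C[f].$$
By (15), the operator $\mathcal B=(\mathfrak a\partial_u+\mathfrak b\partial_\varphi)\mathcal H$ satisfies $[\mathcal Bf]\le C[\mathcal Bf]_2\le C\eta[f]$. We can thus set
$$X=\mathcal H(1+\mathcal B)^{-1}(\omega\mathfrak a-\mathfrak b),\qquad Y=\mathcal H(1+\mathcal B)^{-1}(\nu\mathfrak a).$$
The required equations follow from $Z\mathcal H=(1+\mathcal B)-(1-\Pi)$. All the operators preserve reality. ∎

By Cauchy estimates, for each $u$ the map $(\varphi,s)\mapsto(\varphi+X,s+Y)$ has a holomorphic inverse on slightly smaller strips. For $u=0$ it is a diffeomorphism of $\mathbb R^2$. Define $\tilde\Delta(u,\theta,s)$ by
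$$\Delta(u,\varphi,s)=\tilde\Delta(u,\varphi+X,s+Y).$$
Put $N=\kappa\omega^{\ell-1}$ and $\Delta^{(1)}=\sigma_1^u-\sigma_1^s$. Lemma 8, (13) and Cauchy estimates give, for $u\in\Diamond$, $|\operatorname{Im}\theta|\le\frac12$ and $|\operatorname{Im}s|\le R_1-1$,
$$(\partial_u+\omega\partial_\theta+\nu\partial_s)\tilde\Delta\approx0,\qquad|\tilde\Delta|\le CN,\qquad|\tilde\Delta-\Delta^{(1)}|\le C\eta N. \tag{16}$$

### 3.2. Fast and slow harmonics

Let $u_*=i(\pi/2-2/\omega)$ and $\delta=e^{i\omega u_*}=e^{2-\pi\omega/2}$. Put $F(\theta,s)=\tilde\Delta(0,\theta,s)/N$.

**Proposition 9.** *There are constants $K\ge1$ and $c_*\ne0$, independent of $\omega$ and $\kappa$, such that for real $\theta,s$*
$$\bigl|F-F_0(s)-\delta\operatorname{Re}(A(s)e^{i\theta})\bigr|\le K\delta^2. \tag{17}$$
*Here $F_0$ and $A$ are periodic and holomorphic on $|\operatorname{Im}s|\le4R_0$, and $F_0$ is real on $\mathbb R$. On that strip, as $\omega\to\infty$,*
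$$|F_0|\le C\omega^{-\ell},\qquad|A-c_*B|\le C\eta+o(1).$$
*If condition (b) holds, then also $\max F-\min F\ge\sqrt\delta$ for large $\omega$.*

*Proof.* **Fast harmonics.** Write $\tilde\Delta=\sum_n\tilde\Delta_n(u,s)e^{in\theta}$. For $n\ge1$, integrate the derivative of $e^{in\omega u}\tilde\Delta_n(u,s+\nu u)$ from $0$ to $u_*$. By (16),
$$\tilde\Delta_n(0,s)=\delta^n\tilde\Delta_n(u_*,s+\nu u_*)+O(\omega^Ce^{-12\omega-n/2}),\qquad|\operatorname{Im}s|\le4R_0 .$$
For real $s$, the negative harmonics are the complex conjugates. This gives (17) with
$$F_0=\tilde\Delta_0(0,\cdot)/N,\qquad A=2\tilde\Delta_1(0,\cdot)/(N\delta).$$
The bound on $F_0$ holds because $|\Delta|\le C\kappa/\omega$ at $u=0$.

By the last estimate in (16), it remains to compute the first harmonic of $\Delta^{(1)}$ at $(u_*,s+\nu u_*)$. By (11) and its reflected version, this harmonic equals
$$-\kappa\sum_{n_j=1}c_je^{il_j(s+\nu u_*)}\int e^{-ia_jq_0(w)}e^{i(\omega+l_j\nu)(w-u_*)}\,dw .$$
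The contour comes in along $u_*+(-1+\frac i2)\mathbb R_+$ and leaves along $u_*+(1+\frac i2)\mathbb R_+$. The function $q_0$ is continued analytically along it.

Substitute $w=i\pi/2-i\lambda/\omega$. Then $\lambda$ runs over a fixed Hankel contour, which passes through $2$ and surrounds the negative real axis. On it, $\omega^{-\ell}e^{-ia_jq_0(w)}$ is uniformly bounded. By (9), this function tends to $0$ if $a_j<a$, and to a nonzero constant times $\lambda^{-\ell}$ if $a_j=a$. The exponential factor tends to $e^{\lambda-2}$ and decays uniformly at infinity. Hankel's formula gives
$$\int\lambda^{-\ell}e^\lambda\,d\lambda=\frac{2\pi i}{\Gamma(\ell)}\neq0,$$
where $\Gamma$ is here Euler's function. Dominated convergence now proves the estimate for $A$.

**Slow harmonics.** We work in the fixed domain $\mathcal D'$ obtained by replacing $d$ with $1$ in the definition of $\mathcal D$. The paths in (11) that start in $\mathcal D'$ stay in it. Hence $\mathcal G$ gains a factor $1/\omega$ there on the modes $n\ne0$.

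We have $\mathcal L(ih_j/\Lambda_j)=-h_j+O(\omega^{-2})$. For real $\Omega\ne0$, the equation $\xi g'+i\Omega g=f$ has only one solution holomorphic at $0$. It follows that
$$\sigma_1^u=\kappa\sum_j\frac{ih_j}{\Lambda_j}+O(\omega^{-3}).$$
On a fixed complex neighborhood of $0\le\xi\le1$, Cauchy estimates then give, with errors $O(\omega^{-3})$,
$$\partial_q\sigma^u_1=\kappa\sum_j\frac{a_jh_j}{\Lambda_j}\Bigl(1+\frac{ip_0'}{\Lambda_j}\Bigr),\qquad\partial_\varphi\sigma^u_1=-\kappa\sum_j\frac{n_jh_j}{\Lambda_j}.$$
When $n_j+n_{j'}=0$ we have $\Lambda_j^{-1}+\Lambda_{j'}^{-1}=O(\omega^{-2})$. Therefore $\langle Q(\sigma_1^u)\rangle=\kappa^2\mathcal P+O(\omega^{-4})$.

Next, $\nabla\rho=O(\omega^{-2})$, $\nabla(\rho-\langle\rho\rangle)=O(\omega^{-3})$, and $\langle\nabla\sigma_1^u\rangle=0$. So $\rho$ changes this average only by $O(\omega^{-4})$:
$$\langle Q(\sigma^u)\rangle=\kappa^2\mathcal P+O(\omega^{-4}). \tag{18}$$
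By reflection, the same formula holds for $\sigma^s$ on a complex neighborhood of $\pi\le q\le2\pi$.

Fix $l\ne0$. Let $f^u(u)$ and $f^s(u)$ be the $(0,l)$ modes of $Q(\sigma^u)$ and $Q(\sigma^s)$. For large $\omega$, (12) gives $(\partial_u+il\nu)\sigma^{u,s}_{0l}=-f^{u,s}$. These functions converge exponentially at $-\infty$ and $+\infty$, respectively. Hence
$$\Delta_{0l}(0)=\frac{f^s(\infty)-f^u(-\infty)}{il\nu}-\int_{-\infty}^0\bigl(f^u-f^u(-\infty)\bigr)e^{il\nu u}du-\int_0^\infty\bigl(f^s-f^s(\infty)\bigr)e^{il\nu u}du .$$
By (18) and Cauchy estimates, this equals $-\kappa^2\mathcal M_l+O(\omega^{-4})$.

Under (b), the oscillation of $\Delta(0,\cdot,\cdot)$ is thus at least $c\kappa^2\omega^{-3}$. It equals the oscillation of $NF$, and $\delta$ is exponentially small. This proves the last assertion. ∎

### 3.3. Construction of windows

We now find a bounded region that traps a minimum of $F$. The minimum need not be nondegenerate.

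**Lemma 10.** *Let $B\not\equiv0$ be a trigonometric polynomial with no multiple real zero and with all zeros in $|\operatorname{Im}s|<R_0$. Let $K\ge1$. There are $\epsilon_0,C>0$ with the following property.*

*Let $F:\mathbb T^2\to\mathbb R$ be continuous and satisfy (17), where $0<\delta\le\epsilon_0$ and $F_0$ is real on $\mathbb R$. Assume that $F_0$ and $A$ are periodic and holomorphic on $|\operatorname{Im}s|\le4R_0$, with $|F_0|\le\epsilon_0$ and $|A-B|\le\epsilon_0$ there. Assume also either (a) or $\max F-\min F\ge\sqrt\delta$.*

*Then there are an open set $\mathcal W\subset\mathbb R^2$ of diameter at most $C$ and a point $P^0\in\mathcal W$ such that $F\ge F(P^0)+\delta^2$ on $\partial\mathcal W$.*

*Proof.* Let $s_0$ be a minimum point on $\mathbb R$ of $F_-=F_0-\delta|A|$. Let $J$ be the component of $\{F_-<F_-(s_0)+3K\delta^2\}$ that contains $s_0$.

*Step 1: $J\neq\mathbb R$, so $J$ has length at most $2\pi$.* Suppose that $J=\mathbb R$. Then $\max F-\min F\le C\delta<\sqrt\delta$, so we are in case (a). Put
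$$G=\frac{F_0-F_-(s_0)}{\delta},\qquad A^*(s)=\overline{A(\bar s)}.$$
On $\mathbb R$ we have $0\le G-|A|\le3K\delta$. Thus the holomorphic function $G^2-AA^*$ is $O(\delta)$ on $\mathbb R$ and $O(\delta^{-2})$ on $|\operatorname{Im}s|\le4R_0$. By the three lines theorem, it is $O(\delta^{1/4})$ on $|\operatorname{Im}s|\le R_0$.

If this happened for a sequence $\epsilon_0\to0$, the functions $G$ would be uniformly bounded on the smaller strip. A subsequence would converge to a holomorphic square root of $BB^*$ that equals $|B|$ on $\mathbb R$. All zeros of $BB^*$ lie in $|\operatorname{Im}s|<R_0$, so this square root would extend to an entire function. This contradicts (a).

*Step 2: $|A|\ge3K\delta$ on $\bar J$.* Suppose that $s_1\in\bar J$ and $|A(s_1)|<3K\delta$. The real zeros of $B$ are simple, so $|A'(s_1)|\ge2c$ for a constant $c>0$ depending only on $B$. Take $x=K_1\delta$ with $K_1=10K/c$. For small $\epsilon_0$ we have $|A(s_1\pm x)|\ge cx-3K\delta$. Since $|F_0''|\le C\epsilon_0$,
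$$F_-(s_1+x)+F_-(s_1-x)\le2F_-(s_0)+(18K-2cK_1+C\epsilon_0K_1^2)\delta^2<2F_-(s_0).$$
This contradicts the choice of $s_0$.

*Step 3.* Choose a continuous branch of $\arg A$ on $\bar J$. Its variation is bounded. Indeed, $A'/A$ is bounded away from the real zeros of $B$. Near each of these zeros, $A$ is a linear factor times a function with bounded logarithmic derivative. Put
$$\mathcal W=\{(\theta,s):\ s\in J,\ |\theta+\arg A(s)-\pi|<\pi/2\},\qquad P^0=(\pi-\arg A(s_0),s_0).$$
By (17), $F(P^0)\le F_-(s_0)+K\delta^2$.

At a boundary point with $s\in\partial J$, we have $F\ge F_-(s)-K\delta^2$. At the other boundary points, $F\ge F_-(s)+\delta|A(s)|-K\delta^2$. By the definition of $J$ and Step 2, in both cases $F\ge F_-(s_0)+2K\delta^2$. ∎

Apply Lemma 10 to $c_*B$ and return to the variables $(\varphi,t)$. Since $N\delta^2\ge e^{-4\omega}$ for large $\omega$, we obtain the following.

**Proposition 11.** *Under the hypotheses of Theorem 5, for every large $\omega$ there are an open set $\mathcal W(\omega)$ in the $(\varphi,t)$-plane, of diameter at most $C$, and a point $P^0(\omega)\in\mathcal W(\omega)$ with this property: on $\partial\mathcal W(\omega)$, the function $\Delta(0,\varphi,\nu t)$ exceeds its value at $P^0(\omega)$ by at least $e^{-4\omega}$.*

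We call $\mathcal W(\omega)$ a *window* and $P^0(\omega)$ its *center*. Its translates by $2\pi\mathbb Z\times(2\pi/\nu)\mathbb Z$ have the same property.

## 4. Arnold diffusion

The Lagrangian of (4) is
$$L=\tfrac12\dot q^2+\tfrac1{2m}\dot\varphi^2+1-\cos q-\kappa h .$$
For a curve in the slab, put $\mathbf d=(d_1,d_2)=(\dot q-U_q,\ \dot\varphi-mU_\varphi)$. Proposition 7 gives
$$L\approx\frac{dU}{dt}+\frac{d_1^2}{2}+\frac{d_2^2}{2m}. \tag{19}$$
We first describe one passage near the torus.

**Lemma 12.** *Let $P=(-\pi,\varphi,t)$ and $P'=(\pi,\varphi',t')$ satisfy*
$$\tfrac12e^{5\omega}\le t'-t\le2e^{5\omega},\qquad\vartheta(P')-\vartheta(P)=O(\omega).$$
*Among $H^1$ curves in the slab from $P$ to $P'$, the minimal action is*
$$U(P')-U(P)+O(\omega^2e^{-5\omega}).$$
*Every minimizer lies in the interior of the slab, is a trajectory, and satisfies $|\mathbf d|\le1/\omega$.*

*Proof.* Follow the field $\Xi$ forward from $P$ and backward from $P'$, in both cases until $|\zeta|=e^{-5\omega}$. By Proposition 7, each arc takes time $O(\omega)$ and changes $\vartheta$ by $O(\omega)$. On these arcs $\mathbf d=0$.

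Join the two arcs by the curve on which $\zeta$ and $\vartheta$ are affine functions of time. On it, $\dot\zeta$, $\dot\vartheta$, $\Xi\zeta$ and $\Xi\vartheta$ are all $O(\omega e^{-5\omega})$. Since
$$\dot\zeta-\Xi\zeta=d_1-\gamma_\varphi d_2,\qquad\dot\vartheta-\Xi\vartheta=(1+\psi_\varphi)d_2,$$
the whole curve satisfies
$$\int|\mathbf d|^2dt\le C\omega^2e^{-5\omega}. \tag{20}$$
Along any admissible curve, the error in (19) integrates to $O(\omega^Ce^{-7\omega})$. This proves the estimate for the action. Minimizers exist by the direct method, and they also satisfy (20).

A curve that reaches the boundary of the slab must cross one of the zones $\pi\le|q|\le\pi+\frac12$ from right to left. There $U_q\ge1$, so $d_1^2\ge4\max(-\dot q,0)$, and hence $\int d_1^2\,dt\ge2$. This contradicts (20). Minimizers are therefore interior and solve the Euler–Lagrange equations.

In particular their acceleration is bounded, so $|\dot{\mathbf d}|\le C(\omega+|\mathbf d|)$ almost everywhere. If $|\mathbf d|>1/\omega$ at some time, then $|\mathbf d|\ge1/(2\omega)$ on an interval of length $c\omega^{-2}$. This again contradicts (20). ∎

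### 4.1. Proof of Theorem 5

**The frequencies.** The hypothesis on $v$ gives $e^{10v(t)}\le e^{10v(0)}+10|t|$. Hence $e^{-5v}$ is not integrable at either end of $\mathbb R$. For $k\in\mathbb Z$, define $T_k$ and $\omega_k$ by
$$\int_0^{T_k}e^{-5v}dt=k,\qquad\omega_k=v(T_k).$$
Since $|\frac d{dt}e^{5v}|\le5e^{-5v}$, we have $|e^{5v}-e^{5\omega_k}|\le10$ on $[T_{k-2},T_{k+2}]$. Therefore
$$T_k-T_{k-1}=e^{5\omega_k}+O(1),\qquad|v-\omega_k|\le Ce^{-5\omega_k}\quad\text{on }[T_{k-2},T_{k+2}]. \tag{21}$$

**The windows.** On the $k$-th slab $|q-2\pi k|\le\pi+\frac12$, put
$$U_k=U_{\omega_k}\circ\mathcal T^{-k},\qquad\vartheta_k=\vartheta_{\omega_k}\circ\mathcal T^{-k}.$$
Regard $\mathcal W(\omega_k)$ as a subset of $\{q=\pi\}$. Let $\mathcal W_k\subset\{q=(2k+1)\pi\}$ be the image under $\mathcal T^k$ of one of its lattice translates, and let $P_k^0$ be its center.

Choose the translation in time so that $t=T_k+O(1)$ on $\mathcal W_k$. A translation by $2\pi$ in $\varphi$ adds $2\pi$ to each $\vartheta_k$. We can therefore choose the translations in $\varphi$ successively, starting from $k=0$ in both directions, so that $\vartheta_k$ has oscillation $O(\omega_k)$ on $\overline{\mathcal W}_{k-1}\cup\overline{\mathcal W}_k$. Lemma 12 then applies to every pair of points in consecutive closed windows.

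**Minimization.** Fix $n\ge1$. Consider the $H^1$ curves from $P_{-n}=P^0_{-n}$ to $P_n=P^0_n$ that pass through marked points $P_k\in\overline{\mathcal W}_k$ and stay in the $k$-th slab between $P_{k-1}$ and $P_k$. These constraints are closed under uniform convergence, so the action attains its minimum. Each piece of a minimizer is a minimizer as in Lemma 12.

Suppose that $P_k\in\partial\mathcal W_k$ for some $|k|<n$. By Lemma 12, the minimal action of the two pieces adjacent to $P_k$, as a function of $P_k$, equals
$$(U_k-U_{k+1})(P_k)+\mathrm{const}+O(\omega_k^2e^{-5\omega_k}).$$
By (21) and properties 3 and 4 of Proposition 7, we may replace $U_k-U_{k+1}$ here by the splitting potential of frequency $\omega_k$, composed with $\mathcal T^{-k}$. By Proposition 11, moving $P_k$ to $P_k^0$ then lowers the action by at least
$$e^{-4\omega_k}-C\omega_k^2e^{-5\omega_k}>0,$$
which is impossible. So every $P_k$ is interior to its window.

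By Lemma 12, $\dot q=2+O(1/\omega_k)$ on both sides of $P_k$. A sufficiently $C^1$-small variation supported near the time of $P_k$ thus crosses the section inside $\mathcal W_k$ and respects the slab constraints. Hence the Euler–Lagrange equations hold across $P_k$, and the whole minimizer is a trajectory. By Lemma 12, Proposition 7 and (21), it satisfies (7) on its interval of definition.

Finally, let $n\to\infty$. The points $P_0$ and the velocities at them stay in a compact set. A subsequence of these trajectories converges, uniformly on bounded time intervals, to a trajectory that satisfies (7) on $\mathbb R$. ∎

### 4.2. Proofs of Theorems 1–4

**Theorem 2 and part 2 of Theorem 4.** Suppose that $B$ has exactly two harmonics. Then its zeros are simple, and on $\mathbb R$
$$|B|^2=r_0+r_1\cos(ls+\phi),\qquad0<r_1\le r_0,\quad l\ne0 .$$
If $r_1<r_0$, the right side has simple complex zeros and so has no entire square root. If $r_1=r_0$, the function $|B|$ has corners. In both cases (a) holds. Together with Section 1.3, this proves Theorem 2.

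In part 2 of Theorem 4, the Hamiltonian already has the form (4)–(5), with $a=m=\nu=1$ and $\kappa=\varepsilon$. Here $B=\frac14(b_1+b_2e^{\pi/2}e^{-is})$ has two harmonics, so Theorem 5 applies for small $|\varepsilon|\neq0$. ∎

**Theorem 1 and part 1 of Theorem 4.** Take $\alpha=(1,1)$ and $\beta=(1,0)$. In both systems,
$$\mathcal K\subset\{\pm(1,1),\pm(1,0),\pm(0,1),\pm(1,-1)\},$$
and $V_\alpha$ is a nonzero constant. So (H1) and (H2) hold, with $a=\frac12$.

Only $V_{\pm\beta}$ depend on time. They are nonzero multiples of $1+\mu\cos t$, where we put $\mu=\varepsilon b_2$ in the case of Theorem 4. The derivative of this function vanishes only for real $t$. Hence $B$, which is a multiple of $1+\mu\cos(s+i\pi\nu/2)$, has no multiple real zero.

We check (b) with $l=2$. In (6), the harmonic $e^{2is}$ comes only from the two terms $c_\pm e^{\pm i(\varphi-aq)+is}$ of $h$, and $c_+c_-\neq0$. Thus
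$$\mathcal P_2=\frac{(a^2+m)c_+c_-}{(\omega-ap_0)^2-\nu^2},\qquad\mathcal P_2-\mathcal P_2(0)=\frac{2a(a^2+m)c_+c_-}{\omega^3}\,p_0+O\Bigl(\frac{p_0}{\omega^4}\Bigr).$$
Since $p_0(q_0(u))=2/\cosh u$, we obtain
$$\lim_{\omega\to\infty}\omega^3\mathcal M_2=\frac{4\pi a(a^2+m)c_+c_-}{\cosh\pi\nu}\ne0 .$$
Theorem 5 applies for all nonzero values of the parameters. ∎

**Theorem 3.** The bounded case was treated in Section 1.2. For the other case, let $\alpha=k_1$ be a longest side. The numbers $-k_2\cdot\alpha/|\alpha|^2$ and $-k_3\cdot\alpha/|\alpha|^2$ have sum $1$ and modulus less than $1$. Label the sides so that the first number is at least $\frac12$, and put $\beta=-k_2$. Then $-k_3=\alpha-\beta$, and (H2) holds.

In a suitable uniformly moving frame, the first two waves are static and the third has frequency $\nu_1+\nu_2+\nu_3\neq0$. Rescale time so that this frequency is $\pm1$. Then (H1) holds, and $B$ is a nonzero constant.

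Let $l=\pm1$ be the frequency of the term with wave vector $\alpha-\beta$. Only the pair $\beta$, $\alpha-\beta$ contributes to $\mathcal P_l$. Its factor in (6) is
$$a(1-a)-m=k_2\cdot k_3/|\alpha|^2\neq0 .$$
So $\omega^2\mathcal P_l$ converges in $C^1$ to a nonzero multiple of $e^{-iq}$. Finally,
$$e^{-iq_0}-1=-2\operatorname{sech}^2u-2i(\operatorname{sech}u)',$$
and for real $\Omega\ne0$
$$\int_{\mathbb R}(e^{-iq_0(u)}-1)e^{i\Omega u}du=-\frac{4\pi\Omega e^{\pi\Omega/2}}{\sinh\pi\Omega}\neq0 .$$
Hence (b) holds, and Theorem 5 applies. ∎

## Appendix A. Proof of Proposition 6

The norms satisfy
$$\|fg\|_{r+r'}\le\|f\|_r\|g\|_{r'},\qquad\|f\|_r\le C\omega^{\max(r'-r,0)}\|f\|_{r'}. \tag{22}$$

**The paths.** Let $\xi\in\mathcal D$ and $\xi_x=\xi e^{-\varsigma x}$, with $x\ge0$ and $\varsigma\in\{1,1\pm\frac i2\}$. Between $\xi$ and $\xi_x$, the function $\log|\xi|+|\arg\xi|$ decreases by at least $x/2$. So $\xi_x\in\mathcal D$. This function equals $\pi/2$ at $\pm i$ and is Lipschitz near these points, so $\tau(\xi_x)\ge c\min(x,1)$. Also $\tau(\xi_x)\ge\tau(\xi)-Cx$. Combining the two bounds,
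$$\tau(\xi_x)\ge c\bigl(\tau(\xi)+\min(x,1)\bigr). \tag{23}$$

**The operator $\mathcal G$.** Let $0\le r\le5$, and suppose that $|f_{nl}|\le\tau^{-r}$. On the ray $w=\varsigma x$ in (11), we have $|e^{-i\Omega w}|=e^{-|\Omega|x/2}$. By (23), the integral $g$ in (11) satisfies $|g|\le C\tau^{-r}/|\Omega|$.

The equation $\xi g'=f_{nl}-i\Omega g$ then gives $|g'|\le C\tau^{-r}$; on $|\xi|\le1/5$ we use the maximum principle. The same bound holds for $g'$ and $g$ in the mode $(0,0)$, where $\xi g'=f_{00}-f_{00}(0)$. Using (9), (10) and $1/\omega\le C\tau$, we conclude that
$$\|\mathcal Gf\|_r+\|\nabla\mathcal Gf\|_{r-1}\le C\|f\|_r. \tag{24}$$

By (9), $\|h\|_\ell+\|\partial_\xi h\|_{\ell+1}\le C$. For large $\omega$ we have $\Pi h=h$, and all modes of $h$ have $|\Omega|\ge|n|\omega/2\ge\omega/2$. Applying the bound for $g$ to $h$, and differentiating (11) under the integral sign, we obtain
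$$\|\sigma_1\|_\ell+\|\nabla\sigma_1\|_\ell\le C\kappa/\omega .$$

**The fixed point.** Consider the map $f\mapsto Q(\sigma_1-\mathcal Gf)$ on the ball $\|f\|_{2\ell}\le M\kappa^2/\omega^2$. By (22) and (24),
$$\|\nabla\mathcal Gf\|_\ell\le C\omega^{\max(\ell-1,0)}\|f\|_{2\ell}\le C\,\frac{\eta\omega}{\kappa}\,\|f\|_{2\ell}.$$
Choose $M$ large and then $\eta$ small. The map then sends the ball into itself and has Lipschitz constant $C\eta<\frac12$. It preserves reality.

Let $f$ be its fixed point, and put $\rho=\mathcal Gf$ and $E=f_{00}(0)$. This gives (12) and all the bounds in (13) except the one on $\|\rho\|_\ell$.

For that bound, note that $\|\partial_\xi\rho\|_{\ell+1}=4\|\partial_q\rho\|_\ell\le C\eta\kappa/\omega$. Integrate radially from $0$, using (23) and $\ell>0$. By (24), the value at $\xi=0$ contributes at most $C\kappa^2/\omega^2\le C\eta\kappa/\omega$.

**Dependence on $\omega$.** Let $\omega\le\omega'\le\omega+1$, and restrict both fixed points to the smaller domain, which is that of $\omega$. Write $g_\Omega$ for the integral operator in (11). By uniqueness of the solution holomorphic at $0$,
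$$g_\Omega-g_{\Omega'}=in(\omega'-\omega)\,g_\Omega g_{\Omega'} .$$
The multipliers $\chi_l$ are uniformly Lipschitz in $\omega$. By (10), the difference $\mathcal G_\omega-\mathcal G_{\omega'}$ therefore satisfies (24) with an extra factor $|\omega-\omega'|$. Subtracting the two fixed point equations gives
$$\|f_\omega-f_{\omega'}\|_{2\ell}\le C\eta\|f_\omega-f_{\omega'}\|_{2\ell}+C|\omega-\omega'| .$$
The Lipschitz bounds for $E$ and $\sigma$ follow. ∎
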